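\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Singular minimal hypersurfaces and phase transitions]{From minimal hypersurfaces with non-minimizing singularities to phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n+1\geq 4$. Let $W$ be a smooth function on $\R$ which is positive except at $\pm1$, where $W=0$ and $W''>0$. For $\e>0$, the critical points of
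\[
E_\e(u):=\int_M\big(\e^2|\nabla u|^2+W(u)\big)\,dv_g
\]
are the solutions of the Allen--Cahn equation
\begin{equation}\label{AC}
-\e^2\Delta_g u+\tfrac12W'(u)=0 .
\end{equation}

When $\e$ tends to $0$ and $E_\e(u)/\e$ stays bounded, the solutions approach $\pm1$ away from a limit interface. For minimizers this interface minimizes area \cite{Mod}, and in general it is a stationary integral varifold \cite{HT}. It may well be singular. If the Morse indices are bounded, the singular set has dimension at most $n-7$ and the tangent cones are stable \cite{TW,Gua}. Without such a bound, conical points already occur in $\R^4$ \cite{CT}.

\section{Statement of the problem}

F. Pacard and M. Ritor\'e asked which minimal hypersurfaces are limit interfaces, and they proved the following.

\begin{theorem}[\cite{PR}]\label{thPR}
Let $N$ be a smooth closed embedded minimal hypersurface which is the common boundary of two open sets $M^\pm$ partitioning $M-N$. If $N$ has no nontrivial Jacobi field then, for all small $\e$, there is a solution $u_\e$ of \eqref{AC} such that
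\begin{equation}\label{conv}
u_\e\to\pm1\ \text{locally uniformly in }M^\pm,\qquad
\frac{E_\e(u_\e)}{2\e}\to|N|\int_{-1}^1\sqrt W .
\end{equation}
\end{theorem}

In \cite[\S5]{PR} they pointed to the stable minimal cones which exist for $n+1\geq8$, and proposed to extend the analysis to singular hypersurfaces. This is the question studied here:

\medskip
(P)\hspace{8mm}\parbox{105mm}{\em Let $N$ be a singular minimal hypersurface whose Jacobi operator is nondegenerate. Is $N$ the limit of the nodal sets of solutions of \eqref{AC}, for the given metric?}
\medskip

The basic singularities are the quadratic cones
\[
C_{p,q}:=\{(x,y)\in\R^{p+1}\times\R^{q+1}\ :\ p\,|y|^2=q\,|x|^2\},\qquad p,q\geq1,\quad p+q=n-1 .
\]
They are unstable when $n\leq6$ and stable when $n\geq7$. The stable ones minimize area, with the exception of $C_{5,1}\simeq C_{1,5}\subset\R^8$ \cite{BDG,Sim,Law}.

We consider (P) for the quadratic cones which do not minimize area. One might expect stability to help, but the opposite happens. With one unstable singular point the answer is always positive, although $N$ has infinite Morse index. With one singular point modelled on the stable cone $C_{5,1}$ the answer can be negative, and it is not determined by the Jacobi operator.

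\section{Definitions and Preliminaries}

The symbol $\cO(r^\gamma)$ stands for a quantity whose derivatives of each order $j\geq0$ are bounded by $c_j\,r^{\gamma-j}$. The constants never depend on the small parameters $\e$ and $\lambda$.

\subsection{Admissible hypersurfaces}

\begin{definition}
A closed set $N\subset M$ is an \emph{admissible hypersurface with quadratic singularities} $o_1,\dots,o_k$ if:
\begin{itemize}
\item[(i)] $N^*:=N-\{o_1,\dots,o_k\}$ is a smooth embedded hypersurface, and $N$ is the common boundary of two open sets $M^\pm$ partitioning $M-N$;
\item[(ii)] around each $o_i$ there is a chart, smooth away from $o_i$, in which $N$ is a quadratic cone $C_i$ and $g=g_{\rm eucl}+\cO(r^{2\eta})$. Here $r$ is the distance to the origin and $\eta\in(0,1/8]$ is fixed.
\end{itemize}
We call $N$ minimal if $N^*$ is.
\end{definition}

Condition (ii) holds if, in normal coordinates, $N$ is the graph over $C_i$ of a function $\cO(r^{1+2\eta})$. We extend $r$ to a smooth positive function on $M-\{o_1,\dots,o_k\}$, and write $\Gamma_i$ for the link of $C_i$. The unit normal $\nu$ points into $M^+$. After exchanging $x$ and $y$ if necessary, $M^+$ corresponds in each chart to the side of the cone which contains $\{x=0,\ y\neq0\}$.

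\subsection{The Jacobi operator}

If $d$ is the signed distance to an oriented hypersurface, its mean curvature is $H:=-\Delta d$, so that $H\nu$ is the mean curvature vector. The linearization of $H$ along normal graphs is
\[
\cL:=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu).
\]
In the metric $e^{2f}g$ the mean curvature becomes
\begin{equation}\label{conf}
e^{-f}(H-n\,\del_\nu f).
\end{equation}

On a quadratic cone $C$ with link $\Gamma$ we have $|A|^2=(n-1)r^{-2}$, and the first nonzero eigenvalue of $-\Delta_\Gamma$ is $n-1$. For $3\leq n\leq6$ we set
\[
\mu:=\frac{n-2}2,\qquad\omega:=\sqrt{n-1-\mu^2}>0 .
\]
With $\tau=\log r$ we then have
\begin{equation}\label{cone}
r^{\mu+2}\,\cL_C\,(r^{-\mu}\,y)=\del_\tau^2y+\Delta_\Gamma y+\omega^2y .
\end{equation}
Thus the only indicial roots with real part in $(2-n,0)$ are $-\mu\pm\ii\omega$, and they belong to radial functions.

\subsection{Nondegeneracy}\label{ssnd}

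\begin{definition}
A minimal hypersurface with quadratic singularities is \emph{nondegenerate} if $\cL w=0$ has no nontrivial bounded solution on $N^*$.
\end{definition}

Assume that $3\leq n\leq6$. We use the theory of elliptic operators on manifolds with conical points \cite{LM} in the following form. Let $\cL_\delta$ be the operator $\cL$ acting from the H\"older space of functions of size $r^\delta$ to that of functions of size $r^{\delta-2}$. It is Fredholm unless $\delta$ is the real part of an indicial root, and its cokernel is the kernel of $\cL_{2-n-\delta}$. Its index jumps by $2k$ at $\delta=-\mu$, hence it equals $k$ for $\delta\in(2-n,-\mu)$. For $\delta\in(-\mu,0)$ the kernel consists of the bounded Jacobi fields. For $\delta\in(2-n,-\mu)$ each element of the kernel has an expansion
\begin{equation}\label{exp}
w=\Re\big(z_i\,r^{-\mu+\ii\omega}\big)+\cO(r^{-\mu+2\eta})\quad\text{near }o_i,\qquad z_i\in\C .
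\end{equation}

If $N$ is nondegenerate, $\cL_\delta$ is therefore onto for $\delta\in(2-n,-\mu)$, and the coefficients $z=(z_1,\dots,z_k)$ in \eqref{exp} fill a real subspace
\[
\Lambda\subset\C^k,\qquad\dim_\R\Lambda=k .
\]
Green's formula gives $\sum_i|\Gamma_i|\,\Im(\bar z_iz_i')=0$ for $z,z'\in\Lambda$. In other words, $\Lambda$ is Lagrangian.

\section{Statement of the results}

\begin{theorem}\label{th1}
Assume that $3\leq n\leq6$. Let $N\subset(M,g)$ be an admissible nondegenerate minimal hypersurface with one quadratic singularity. Then:
\begin{itemize}
\item[(i)] There are smooth embedded separating nondegenerate minimal hypersurfaces $N_j$ of $(M,g)$ which converge to $N$ in Hausdorff distance, and smoothly with multiplicity one away from the singular set. Their areas tend to $|N|$ and their Morse indices tend to infinity.
\item[(ii)] For all small $\e$ there is a solution $u_\e$ of \eqref{AC} such that \eqref{conv} holds.
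\end{itemize}
\end{theorem}

No symmetry is assumed, and the metric is not changed. Several singular points interact with one another, and for them we need a transversality condition (Definition~\ref{defm}). It can be achieved by a perturbation which leaves $N$ minimal.

\begin{theorem}\label{th2}
Assume that $3\leq n\leq6$. Let $N\subset(M,g)$ be an admissible minimal hypersurface with $k\geq1$ quadratic singularities. Suppose that $k\leq2$, or that $p=q$ for all the cones, as is always the case when $\dim M=4$. Then there are functions $f$, arbitrarily small in ${\mathcal C}^\infty(M)$, vanishing near the singular points and to first order along $N$, such that (i) and (ii) of Theorem~\ref{th1} hold for $N$ in $(M,e^{2f}g)$.
\end{theorem}

This applies for instance to the suspension of a Clifford hypersurface in $S^{n+1}$. Examples with one singular point are obtained as in the first step of \S\ref{ss3}, and they can be made nondegenerate by Proposition~\ref{prgen}.

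Our last result shows that Theorem~\ref{thPR} does not extend to stable singular hypersurfaces, in any dimension where they exist.

\begin{theorem}\label{th3}
Let $n\geq7$ and $W(u)=(1-u^2)^2$. On $M=S^8\times T^{n-7}$ there are a separating hypersurface $N$ and two smooth metrics $g_+$, $g_-$ with the following properties.
\begin{itemize}
\item[(i)] The singular set of $N$ is $\{o\}\times T^{n-7}$. Near it, the two metrics are equal and flat, and $N=C_{5,1}\times T^{n-7}$. The two metrics have the same $2$-jet along $N$.
\item[(ii)] $N$ is minimal for both metrics, with the same Jacobi operator. It is strictly stable: there is $c>0$ such that $-\int w\,\cL w\geq c\int r^{-2}w^2$ for all $w$ compactly supported in its regular part, $r$ being the distance to the singular set. It has no nontrivial bounded Jacobi field.
\item[(iii)] For $g_-$ and all small $\e$ there is a stable solution $u_\e$ of \eqref{AC}, with $u_\e\to\pm1$ locally uniformly in $M^\pm$.
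\item[(iv)] For $g_+$ there is no sequence of solutions of \eqref{AC} with $\e\to0$ whose nodal sets converge to $N$ in Hausdorff distance.
\end{itemize}
\end{theorem}

In (iv) nothing is assumed about the energy, the multiplicity or the index of the solutions.

\section{Comments}

\begin{enumerate}
\item For smooth $N$, Theorem~\ref{thPR} was extended by R. Caju and P. Gaspar \cite{CG} to the case where the Jacobi fields come from isometries. They also gave smooth minimal hypersurfaces which are not limit interfaces; these are necessarily degenerate. A variational proof of Theorem~\ref{thPR}, valid in codimension two as well, is due to G. De Philippis and A. Pigati \cite{DPP}.

\item Entire solutions in $\R^{n+1}$ whose nodal sets are asymptotic to minimal cones are constructed in \cite{CT,PW,LWW,AR}. These are local models, in which the behavior at infinity can be chosen. In a closed manifold it is dictated by the rest of $N$, and both of our phenomena come from this constraint.

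\item Minimizing isolated singularities are removed by moving the boundary or the metric \cite{HS,Wan}. Theorem~\ref{th1} (i) is closer to the minimal hyperspheres of W.-Y. Hsiang \cite{Hsi}, which converge to a suspension and are found by reduction to an ordinary differential equation; see also \cite{Car}. Our proof shows that the oscillation behind these examples survives without symmetry. It selects a geometric sequence of scales at which the singularity can be resolved. A periodic minimal hypersurface of $\R^4$ with singularities $C_{1,1}$ has recently been described in \cite{Tka}.

\item It is known that $C_{5,1}$ minimizes area on one side only \cite{Lin}. A diffuse interface feels a force of order $\e^2$, which in Euclidean space is a multiple of the sum of the cubes of the principal curvatures, as in the work of M. del Pino, M. Kowalczyk and J. Wei \cite{DKW}. In a manifold this force involves the $3$-jet of the metric. In Theorem~\ref{th3} we direct it to one side of $N$ or to the other. Barriers built from a signed distance are classical, see \cite{ESS}.

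\item These results do not settle (P) in general. We treat neither minimizing cones nor cones which are not quadratic, and we do not discuss boundaries or the volume constraint. We do not know whether the perturbation in Theorem~\ref{th2} can be dispensed with when $N$ is nondegenerate.
\end{enumerate}

\section{The canonical profiles}

\subsection{Invariant minimal hypersurfaces}

Write $s=|x|$ and $t=|y|$. The hypersurface $t=t(s)$, oriented toward increasing $t$, has mean curvature
\begin{equation}\label{Hinv}
H=\frac1{\sqrt{1+t'^2}}\Big(\frac{t''}{1+t'^2}+\frac{p\,t'}s-\frac qt\Big).
\end{equation}
Let $S^+$ be the smooth minimal hypersurface given by $H=0$, $t(0)=1$, $t'(0)=0$. Let $S^-$ be defined in the same way with the roles of $x$ and $y$ exchanged. These hypersurfaces are well known \cite{BDG,Ale,ABPRS}, and we recall the facts we need.

\begin{lemma}\label{leS}
The function $t$ is defined for all $s$, one has $t'>0$ for $s>0$, and both $t/s$ and $t'$ tend to $\sqrt{q/p}$. If $n\leq6$ then, outside a compact set, $S^\pm$ is the normal graph over $C_{p,q}$ of a function
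\begin{equation}\label{tail}
\Re\big(c^\pm\,r^{-\mu+\ii\omega}\big)+\cO(r^{1-n}),\qquad c^\pm\in\C-\{0\}.
\end{equation}
If $p=q$ then $c^-=-c^+$.
\end{lemma}

\begin{proof}
We have $t''>0$ wherever $t'=0$, so $t'>0$ and $t\geq1$. Since $t''<0$ when $t'>qs/p$, the solution is global. Put $\tan\theta=t/s$, $\tan\vartheta=t'$ and $\alpha=\vartheta-\theta\in(-\pi/2,\pi/2)$. In the variable $\tau=\log r$ the equation reads
\[
\dot\theta=\tan\alpha,\qquad\dot\alpha=q\cot\theta-p\tan\theta-n\tan\alpha .
\]
The derivative of $\log(\cos^p\theta\,\sin^q\theta\,\cos\alpha)$ is $n\tan^2\alpha$. Hence the orbit stays in a compact set and converges to the only rest point. There the eigenvalues solve $\gamma^2+n\gamma+2(n-1)=0$, so they are $-n/2\pm\ii\omega$ when $n\leq6$. A nonconstant orbit tending to a focus is asymptotic to a nonzero solution of the linearized system, with a quadratic error. This is \eqref{tail}. The last assertion follows by symmetry.
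\end{proof}

Dilating $S^\pm$ by $a>0$ replaces $c^\pm$ by $c^\pm a^{n/2-\ii\omega}$. The coefficients obtained in this way form two logarithmic spirals
\[
\cS^\pm:=\{c^\pm a^{n/2-\ii\omega}:a>0\},\qquad\cS:=\cS^+\cup\cS^- .
\]

\subsection{Barriers for the cone $C_{5,1}$}

In this subsection $C=C_{5,1}\subset\R^8$ and $E^\pm:=\{\pm(\sqrt5\,t-s)>0\}$. We have
\begin{equation}\label{L7}
\cL_C\,r^\gamma=(\gamma+2)(\gamma+3)\,r^{\gamma-2}.
\end{equation}

\begin{lemma}\label{leT}
There are smooth complete hypersurfaces $T,T'\subset E^+$, oriented toward increasing $t$, and $c_1\in(0,1)$, such that
\[
H\leq-c_1\,r^{-9/2}\ \text{ on }T,\qquad H\geq c_1\,r^{-10/3}\ \text{ on }T'.
\]
Outside a compact set they are the normal graphs over $C$ of $r^{-5/2}(1+\cO(r^{-7/2}))$ and $r^{-4/3}(1+\cO(r^{-7/3}))$ respectively. The dilates of $T$ foliate $E^+$.
\end{lemma}

\begin{proof}
Given $a>0$, set $\xi:=s/(\sqrt5\,t)$ and $G:=1+a(1-\xi^2)$, and solve
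\[
t'=\frac{\xi}{\sqrt5\,G},\qquad t(0)=1 .
\]
The solution is smooth and even, and $s\,\xi'=(1+a)\,\xi\,(1-\xi^2)/G$. Hence $\xi$ increases from $0$ to $1$, so that each ray of $E^+$ is met once and transversally. Moreover $1-\xi=c\,s^{-2-2a}(1+\cO(s^{-2-2a}))$ with $c>0$. From \eqref{Hinv} we find
\[
H=\frac{(1-\xi^2)\,\big[(1+a)^2+a^2\xi^2-5aG^2\big]}{5\,t\,G^3\,(1+t'^2)^{3/2}} .
\]
Recall that $1\leq G\leq1+a$. For $a=3/4$ the bracket is at most $-1/8$. For $a=1/6$ it is at least $(1+a)^2/6$. We take for $T$ and $T'$ suitable dilates of these two solutions.
\end{proof}

\begin{lemma}\label{lecap}
There is a smooth radial graph $D$ over an open neighborhood of $\overline{E^-}\cap S^7$ in $S^7$ whose mean curvature vector is nonzero and points away from the origin.
\end{lemma}

\begin{proof}
The hypersurface $S^-$ is a graph $s=s(t)$ with $s''/(1+s'^2)+s'/t-5/s=0$ and $s''(0)=5/2$. As long as $s>\sqrt5\,t$ we have $ss'<5t$. Indeed this holds for small $t>0$, and at a first point of equality we would have $s''=0$ and $(ss'-5t)'=s'^2-5<0$, which is impossible. Hence $s'<\sqrt5<s/t$, and $S^-$ is transverse to the rays until it meets $C$.

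Suppose that it never does. By Lemma~\ref{leS} its dilates foliate $E^-$. The unit normals to the dilates of $T$, to $C$ and to the dilates of $S^-$ then form a vector field which is continuous away from $0$, with positive divergence in $E^+$ and zero divergence in $E^-$. By the divergence theorem $C$ minimizes area, as in \cite{DPa}. This contradicts the theorem of P. Simoes \cite{Sim}, see also \cite{Law}, that $C_{5,1}$ is not area minimizing.

So $S^-$ meets $C$, and it does so transversally by uniqueness for the differential equation. A compact piece of $S^-$ which extends slightly beyond the first intersection is a radial graph. The Jacobi field of dilations does not vanish on it, so we can solve $\cL w=1$ there with zero boundary values, the normal being chosen to point away from the origin. The normal graph of a small positive multiple of $w$ is as required.
\end{proof}

\section{An injectivity result}

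\begin{lemma}\label{leinj}
Let $n\leq6$ and let $S$ be a dilate of $S^\pm$, with coefficient $z\in\cS$. Every Jacobi field of $S$ which tends to $0$ at infinity is a multiple of $X\cdot\nu$, where $X$ is the position vector. Moreover
\[
X\cdot\nu=\Re\big((\tfrac n2-\ii\omega)\,z\,r^{-\mu+\ii\omega}\big)+\cO(r^{1-n}).
\]
\end{lemma}

\begin{proof}
On the graph of a radial function $v$ over the cone, $X\cdot\nu=(v-rv')/\sqrt{1+v'^2}$. This gives the expansion.

For the first assertion we may assume that $S=S^+$. Decompose the Jacobi field into spherical harmonics of degrees $(j,l)$ on $S^p\times S^q$. Each coefficient $w$ tends to $0$ and solves
\[
\frac{(Jw')'}J+|A|^2w=\Big(\frac{j(j+p-1)}{s^2}+\frac{l(l+q-1)}{t^2}\Big)w,\qquad J:=s^pt^q,
\]
where primes now refer to arclength on the profile curve. For $j=l=0$, a solution which is smooth at $s=0$ is determined by its value there, so it is a multiple of $X\cdot\nu$.

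Translations provide the solutions $\sin\vartheta$ for $(j,l)=(1,0)$ and $\cos\vartheta$ for $(j,l)=(0,1)$. By Lemma~\ref{leS} both are positive for $s>0$ and have positive limits. Let $w_*$ be the first one if $j\geq1$, and the second one if $j=0$, $l\geq1$. Then $h:=w/w_*$ is smooth up to $s=0$ and $(Jw_*^2\,hh')'\geq0$. Since $J$ vanishes at $s=0$, the function $h^2$ is nondecreasing. It tends to $0$, so $h\equiv0$.
\end{proof}

\section{The matching condition}

In this section and in the next one, $3\leq n\leq6$. We write $\cS_i^\pm$ and $\cS_i$ for the spirals of the cone $C_i$.

\begin{definition}\label{defm}
A Lagrangian subspace $\Lambda\subset\C^k$ is \emph{matched} if it meets $\cS_1\times\dots\times\cS_k$ transversally at some point $z$, that is
\begin{equation}\label{trans}
\Lambda\cap\prod_i\R\,(\tfrac n2-\ii\omega)\,z_i=\{0\}.
\end{equation}
We say that $N$ is matched if it is nondegenerate and its space $\Lambda$ is matched.
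\end{definition}

Since $\omega\neq0$, a line through the origin of $\C$ always meets the spirals, and always transversally. Hence \emph{a nondegenerate $N$ with one singular point is matched}. For $\sigma\in\R^k$ we denote by $e^{\ii\sigma}$ the map $(z_i)\mapsto(e^{\ii\sigma_i}z_i)$.

\begin{lemma}\label{lesigma}
Suppose that $k\leq2$, or that $p=q$ for all the cones. If $\Lambda$ is Lagrangian, then $e^{\ii\sigma}\Lambda$ is matched for almost every $\sigma$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. For $I\subset\{1,\dots,k\}$ let $\C^I$ be the corresponding coordinate subspace. The space $\Lambda\cap\C^I$ is isotropic. If it has dimension $|I|$ for some proper nonempty $I$, then $\Lambda$ is the product of two Lagrangian subspaces and the induction hypothesis applies. So we assume that $k\geq2$ and that
\begin{equation}\label{irr}
\dim(\Lambda\cap\C^I)<|I|\quad\text{for all proper nonempty }I .
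\end{equation}
Let $\kappa:=2\omega/n$. For a suitable $\theta_i$, the spiral $\cS_i^+$ is the zero set of
\[
\Phi_i(z_i):=\arg z_i+\kappa\log|z_i|-\theta_i\in\R/2\pi\Z .
\]
When $p=q$ we take $\Phi_i$ modulo $\pi$, and then its zero set is $\cS_i$. Let $\Phi:=(\Phi_i)$, defined on $\Lambda\cap(\C-\{0\})^k$. If $-\sigma$ is the image of a regular point of $\Phi$, then $e^{\ii\sigma}\Lambda$ is matched. By Sard's theorem, it suffices to show that the image of $\Phi$ has full measure.

Suppose that $k=2$. By \eqref{irr} the two projections $\Lambda\to\C$ are isomorphisms, and they induce opposite orientations because $\Lambda$ is Lagrangian. So $\Phi_1-\Phi_2$ has nonzero degree on circles around the origin of $\Lambda$. Dilations add the same arbitrary constant to $\Phi_1$ and $\Phi_2$. Hence $\Phi$ is onto.

Suppose that $p=q$. All the $|\Gamma_i|$ are then equal. Fix $\sigma$ and define a continuous map of the unit sphere of $\C^k$ by
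\[
\Psi(z)_i:=z_i\,\exp\ii\big(\theta_i-\sigma_i-\kappa\log|z_i|\big).
\]
It descends to $\C P^{k-1}$. If $\log|z_i|$ is replaced by $\frac12\log(|z_i|^2+\delta)$, we obtain the time one map of a smooth Hamiltonian which depends only on the $|z_i|^2$. These maps converge uniformly to $\Psi$ as $\delta\to0$. By a theorem of A. Givental \cite{Giv}, see also \cite{CJ}, no Hamiltonian diffeomorphism of $\C P^{k-1}$ displaces $\R P^{k-1}$ from itself. Now $\Lambda$ is the image of $\R^k$ by a unitary map, and unitary maps are Hamiltonian. Passing to the limit, we find a unit vector $x\in\R^k$ and $\tau\in\R$ with $e^{\ii\tau}\Psi(x)\in\Lambda$.

The vector $z:=e^{-\tau/\kappa}e^{\ii\tau}\Psi(x)\in\Lambda$ satisfies $\Phi_i(z_i)=-\sigma_i$ for all $i$ in $I:=\{i:z_i\neq0\}$. By \eqref{irr}, the set of $\sigma$ for which this can happen with $I$ proper has measure zero.
\end{proof}

Let $\mathcal A$ be the space of $f\in{\mathcal C}^\infty(M)$ which vanish near the $o_i$ and to first order along $N$. By \eqref{conf}, $N$ is minimal for $e^{2f}g$ and its Jacobi operator is $\cL+V$ with $V=-n\,\del_\nu^2f$. Every $V\in{\mathcal C}^\infty_c(N^*)$ arises in this way.

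\begin{proposition}\label{prgen}
Under the assumptions of Theorem~\ref{th2}, every open neighborhood $\mathcal U$ of $0$ in $\mathcal A$ contains an $f$ for which $N$ is matched.
\end{proposition}

\begin{proof}
\emph{Step 1.} Choose $f\in\mathcal U$ for which the space of bounded Jacobi fields has least dimension, and suppose that this space contains $w\neq0$. Take $\dot V\in{\mathcal C}^\infty_c(N^*)$ with $\int\dot Vw^2>0$. For $\delta\in(-\mu,0)$ and small $t$, the Fredholm operators $\cL_\delta+V+t\dot V$ have kernels of constant dimension. These kernels therefore contain elements $w_t\to w$. Green's formula gives $t\int\dot V\,w\,w_t=0$, a contradiction. Hence the set $\mathcal U'\subset\mathcal U$ on which $N$ is nondegenerate is not empty.

\emph{Step 2.} In any finite dimensional family, $\mathcal U'$ is open and $\Lambda$ depends smoothly on $f\in\mathcal U'$, by the surjectivity noted in \S\ref{ssnd}. A tangent vector to the Lagrangian Grassmannian at $\Lambda$ is identified with the quadratic form $z\mapsto\sum|\Gamma_i|\Im(\bar z_i\dot z_i)$ on $\Lambda$. Rotation of the $i$-th coordinate corresponds to $|\Gamma_i||z_i|^2$. If $w$ is the Jacobi field with coefficients $z$, Green's formula shows that a variation $\dot V$ of the potential corresponds to
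\[
-\frac1\omega\int_N\dot V\,w^2 .
\]
Choose a real $\zeta\in{\mathcal C}_c^\infty(1,2)$ with $\int\zeta\,dr/r=1$ and $\int\zeta\,r^{2\ii\omega}dr/r=0$, and take $\dot V=r^{-2}\zeta(r/\varrho)$ near $o_i$. By \eqref{exp}, $\int\dot Vw^2\to\frac12|\Gamma_i||z_i|^2$ as $\varrho\to0$. The image of the differential of $f\mapsto\Lambda$ is a finite dimensional vector space, hence closed. So it contains the generators of all the rotations $e^{\ii\sigma}$.

\emph{Step 3.} Choose $f_0\in\mathcal U'$ at which this differential has maximal rank, and a subspace $F\subset\mathcal A$ which it maps isomorphically onto its image. A neighborhood of $f_0$ in $f_0+F$ is mapped onto a submanifold $Y$ of the Grassmannian. By maximality, at each point of $Y$ the tangent space is the image of the full differential. The generators of the rotations are thus tangent to $Y$, and $Y$ contains $e^{\ii\sigma}\Lambda(f_0)$ for all small $\sigma$. The spirals do not depend on $f$, and Lemma~\ref{lesigma} completes the proof.
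\end{proof}

\section{The linear problem}

We now assume that $N$ is matched. Let $z$ be as in Definition~\ref{defm}, let $w$ be the Jacobi field with coefficients $z$, and let $S_i$ be a dilate of one of the two profiles of $C_i$ with coefficient $z_i$. The parameter $\lambda$ runs through the sequence $e^{-2\pi j/\omega}$, $j\to\infty$, so that
\[
\lambda^{\ii\omega}=1 .
\]

\subsection{The approximate solution}

Consider the normal graph of $\lambda^{n/2}w$ over $N\cap\{r\geq\sqrt\lambda/4\}$ and, in the $i$-th chart, the hypersurface $\lambda S_i$. By \eqref{exp} and \eqref{tail}, in the region $\sqrt\lambda/2\leq r\leq4\sqrt\lambda$ both are Euclidean normal graphs over $C_i$ of functions of the form
\begin{equation}\label{overlap}
\lambda^{n/2}\Big(\Re\big(z_i\,r^{-\mu+\ii\omega}\big)+\lambda^{\eta}\,\cO(r^{-\mu})\Big).
\end{equation}
We interpolate between these two functions with a cutoff in $\sqrt\lambda\leq r\leq2\sqrt\lambda$. The result is a smooth embedded separating hypersurface $N_\lambda$, on which $r\geq c\lambda$, with the following properties for some fixed $R_0$ and $r_1$:
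\begin{itemize}
\item[(a)] $N_\lambda\to N$ smoothly on compact subsets of $M-\{o_1,\dots,o_k\}$;
\item[(b)] in the $i$-th chart, $\lambda^{-1}N_\lambda\to S_i$ smoothly on compact sets;
\item[(c)] in the neck $R_0\lambda\leq r\leq r_1$, $N_\lambda$ is the normal graph over $C_i$ of a function $\lambda^{n/2}\cO(r^{-\mu})$.
\end{itemize}

Let $[v]_j(y)$ be the ${\mathcal C}^{j,1/2}$ norm of $v$ on a ball of small fixed radius about $y\in N_\lambda$, both being taken for the metric $r(y)^{-2}g$. We set
\[
\beta:=r^\eta+(\lambda/r)^\eta,\qquad\|v\|:=\sup r^\mu\,[v]_2,\qquad\|h\|_*:=\sup r^{\mu+2}\beta^{-1}[h]_0 .
\]

\begin{lemma}\label{leerr}
The mean curvature of $N_\lambda$ satisfies $\|H\|_*\leq c\,\lambda^{(n+\eta)/2}$.
\end{lemma}

\begin{proof}
For $r\geq2\sqrt\lambda$ we have $\cL w=0$, so only quadratic terms remain:
\[
H=\lambda^n\cO(r^{-2\mu-3})=\lambda^{n/2}(\lambda/r)^{n/2}\,\cO(r^{-\mu-2}).
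\]
For $R_0\lambda\leq r\leq4\sqrt\lambda$, we compare the mean curvature operators of $g$ and $g_{\rm eucl}$ on graphs over $C_i$. Both vanish at the zero function, and their derivatives differ by a relative error $\cO(r^{2\eta})$. Hence $\lambda S_i$ has $H=\lambda^{n/2}\cO(r^{2\eta-\mu-2})$. For $r\leq R_0\lambda$ its mean curvature is of order $\lambda^{2\eta-1}$, which is the same bound. By \eqref{overlap}, the cutoff contributes $\lambda^{n/2+\eta}\cO(r^{-\mu-2})$. In all regions, therefore, $H=\lambda^{n/2+\eta}\cO(r^{-\mu-2})$. It remains to note that $\beta\geq\lambda^{\eta/2}$.
\end{proof}

\subsection{Mapping properties}

The weight $r^{-\mu}$ is exactly the indicial one. It is condition \eqref{trans} which makes a uniform estimate possible.

\begin{proposition}\label{prlin}
Let $N_\lambda$ be any family of smooth closed hypersurfaces with properties (a), (b), (c). For small $\lambda$, the Jacobi operator $\cL_\lambda$ of $N_\lambda$ is invertible and $\|v\|\leq c\,\|\cL_\lambda v\|_*$.
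\end{proposition}

\begin{proof}
Since $\cL_\lambda$ has index zero, it is enough to prove the estimate. If it fails, then along a sequence $\lambda\to0$ there are functions $v$ with $\|v\|=1$ and $\|\cL_\lambda v\|_*\to0$.

In the $i$-th neck we regard $v$ as a function on $C_i$ and put $y=r^\mu v$. By (c), the coefficients of $\cL_\lambda$ differ from those of $\cL_{C_i}$ by a relative error of order $r^{2\eta}+(\lambda/r)^{n/2}\leq c\beta$. So \eqref{cone} gives
\[
|\del_\tau^2y+\Delta_{\Gamma_i}y+\omega^2y|\leq c\,\beta .
\]
Let $\bar y(\tau)$ be the mean of $y$ over $\Gamma_i$, and let $m(\tau)$ be the $L^2(\Gamma_i)$ norm of $y-\bar y$. Since $n-1-\omega^2=\mu^2$, we have $m''\geq\mu^2m-c\beta$ wherever $m>0$. Now $\beta''=\eta^2\beta$ with $\eta<\mu$, and $\beta$ is bounded from below at both ends of the neck. The maximum principle gives $m\leq c\beta$, and local elliptic estimates give $|y-\bar y|\leq c\beta$.

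The function $\zeta:=(\bar y-\ii\bar y'/\omega)\,e^{-\ii\omega\tau}$ satisfies $\bar y=\Re(\zeta r^{\ii\omega})$ and $|\zeta'|\leq c\beta$. Let $\zeta_i$ be its value at $r=\sqrt\lambda$, where $\beta$ is minimal. Integrating from this point, we obtain
\begin{equation}\label{neck}
\big|r^\mu v-\Re(\zeta_i\,r^{\ii\omega})\big|\leq c\,\beta\qquad\text{in the $i$-th neck}.
\end{equation}

Along a subsequence, $\zeta_i\to z_i'$ and, by (a), $v$ converges to a Jacobi field $w'$ of $N^*$. By \eqref{neck}, $w'$ has the coefficients $z'$, so $z'\in\Lambda$. By (b), $\lambda^\mu v(\lambda\,\cdot)$ converges to a Jacobi field $w_i$ of $S_i$. Since $\lambda^{\ii\omega}=1$, \eqref{neck} gives
\[
|w_i-\Re(z_i'\,r^{-\mu+\ii\omega})|\leq c\,r^{-\mu-\eta}.
\]
By Lemma~\ref{leinj}, $w_i$ is a multiple of $X\cdot\nu$ and $z'_i\in\R\,(\frac n2-\ii\omega)z_i$. Condition \eqref{trans} forces $z'=0$. Hence $w_i=0$ and, $N$ being nondegenerate, $w'=0$.

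Thus $r^\mu v\to0$ uniformly on $\{r\leq R\lambda\}\cup\{r\geq1/R\}$, for each $R$. On the complement, \eqref{neck} gives $r^\mu|v|\leq o(1)+cR^{-\eta}$. So $\sup r^\mu|v|\to0$, and Schauder's estimates give $\|v\|\to0$, a contradiction.
\end{proof}

\section{Moving the nodal set}

In this section $W=(1-u^2)^2$, and \eqref{AC} reads
\[
\mathcal F(u):=\e^2\Delta u+2(u-u^3)=0 .
\]
We use three classical facts. A solution on a closed manifold satisfies $|u|\leq1$. If $0<u\leq1$ on a fixed open set, then $1-u$ is exponentially small in $1/\e$ on its compact subsets. Finally, a function $U$ with $\mathcal F(U)>0$ cannot touch a solution from below at an interior point.

\subsection{Subsolutions}

Let $\Sigma$ be an oriented hypersurface with signed distance $d$. We expand the mean curvature of the parallel hypersurfaces as
\[
-\Delta d=H+d\,H_1+d^2H_2+\dots,
\]
where $H,H_1,H_2$ are functions on $\Sigma$. In Euclidean space $H_2$ is the sum of the cubes of the principal curvatures. Reversing the orientation changes the signs of $H$ and $H_2$. We set
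\[
m_j:=\int_\R\sigma^j\cosh^{-4}\sigma\,d\sigma\Big/\int_\R\cosh^{-4}\sigma\,d\sigma,\qquad\text{so that }m_1=0,\ m_2>0 .
\]
A family of hypersurfaces has \emph{bounded geometry at scale $r$} if the following holds uniformly. After dilation by $1/r(y)$, a ball of fixed radius about any $y\in\Sigma$ meets $\Sigma$ in a single graph, and the derivatives of all orders of this graph and of the metric are bounded. Then $H_j=\cO(r^{-1-j})$, and the remainder in the above expansion is at most $c\,|d|^3r^{-4}$.

\begin{lemma}\label{lesub}
Consider a family of separating hypersurfaces $\Sigma$ with bounded geometry at scale $r$, where $\e^{9/10}\leq r\leq c$, such that
\begin{equation}\label{barrier}
H+m_2\,\e^2H_2\leq-\e^2r^{-3}.
\end{equation}
For small $\e$ there are smooth functions $U_\Sigma$, depending continuously on $\Sigma$, such that $\mathcal F(U_\Sigma)>0$ and $|U_\Sigma+\e^4|\leq1$. Moreover $U_\Sigma>0$ where $d\geq\e$, and $U_\Sigma=\pm1-\e^4$ where $\pm d\geq11\,\e|\log\e|$.
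\end{lemma}

\begin{proof}
For $j=1,2$ define $\varphi_j$ by $\varphi_j(0)=0$ and
\[
\varphi_j'(\sigma)=\cosh^4\sigma\int_{-\infty}^\sigma(\tau^j-m_j)\cosh^{-4}\tau\,d\tau .
\]
Then $\varphi_j''-4\tanh\sigma\,\varphi_j'=\sigma^j-m_j$ and $|\varphi_j'|\leq c\,(1+|\sigma|^j)$. In Fermi coordinates put
\[
\sigma:=d/\e,\qquad\varphi:=\e^2H_1\,\varphi_1(\sigma)+\e^3H_2\,\varphi_2(\sigma),\qquad\tilde d:=d+\e\varphi .
\]
This makes sense for $|\sigma|\leq\ell+1$, where $\ell:=10\,|\log\e|$. We have
\[
\mathcal F\big(\tanh(\tilde d/\e)\big)=\cosh^{-2}(\tilde d/\e)\,\Big[\e\Delta\tilde d-2\tanh(\tilde d/\e)\,\big(|\nabla\tilde d|^2-1\big)\Big].
\]
Note that $|\varphi|\leq c\,\e^2r^{-2}\ell^2$ and $|\del_\sigma\varphi|\leq c\,\e^2r^{-2}\ell$, and that a tangential derivative costs a factor $1/r$. Up to an error bounded by $c\,\e^4r^{-4}\ell^3$, the bracket is therefore equal to
\[
-\e H(1+\del_\sigma\varphi)-\e^2\sigma H_1-\e^3\sigma^2H_2+\del_\sigma^2\varphi-4\tanh\sigma\,\del_\sigma\varphi ,
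\]
and hence, up to an error of the same size, to
\[
-\e\,(H+m_2\,\e^2H_2)\,(1+\del_\sigma\varphi).
\]
Since $\e\ell^3/r\to0$, \eqref{barrier} shows that the bracket is at least $\frac12\e^3r^{-3}\geq c\,\e^3$.

Let $\zeta(\sigma)$ be a cutoff equal to $1$ for $|\sigma|\leq\ell$ and to $0$ for $|\sigma|\geq\ell+1$. Set
\[
U_\Sigma:=\zeta\,\tanh(\tilde d/\e)+(1-\zeta)\,\mathrm{sign}\,d-\e^4 .
\]
Subtracting $\e^4$ from a function $u$ with $|u|\leq1$ adds $(6u^2-2)\,\e^4+O(\e^8)$ to $\mathcal F(u)$. For $|\sigma|\leq2$ this is negligible compared with $\e^3$. For $|\sigma|\geq2$ it is at least $\e^4$, which dominates the error $O(e^{-2\ell})$ caused by the cutoff.
\end{proof}

The construction is local, so it also applies in a ball which is divided in two by $\Sigma$.

\subsection{Limits of one phase}

\begin{lemma}\label{letouch}
Let $u_j$ be solutions with $\e_j\to0$ and $|u_j|\leq1$, defined on products of balls exhausting $\R^8$ with flat tori. Let $A_j$ be the projection of $\{u_j\leq0\}$ to $\R^8$, and suppose that $\mathrm{dist}(\cdot,A_j)$ converges locally uniformly to the distance to a closed set $K$. Then there is no smooth oriented hypersurface through a point $x_0\in K$ such that $H(x_0)<0$ and $K\subset\{d\leq0\}$ near $x_0$.
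\end{lemma}

\begin{proof}
Suppose that there is one. After bending it slightly, we find a small ball $B$ about $x_0$ and $\delta>0$ such that $\Delta d>0$ near $\overline B$, and
\[
K\cap\overline B\subset\{d\leq0\},\qquad K\cap\del B\subset\{d<-3\delta\}.
\]
For $|a|\leq\delta$ and large $j$, Lemma~\ref{lesub} with $r\equiv1$ gives a subsolution $U_a$ attached to $\{d=a\}$. We regard it as constant along the torus. The compact sets $\overline B\cap\{d\geq\delta/2\}$ and $\del B\cap\{d\geq-2\delta\}$ do not meet $K$, so $u_j>1-\e_j^4$ over them. Hence $U_\delta<u_j$ over $\overline B$, and $U_a<u_j$ over $\del B$ for all $|a|\leq\delta$. Decreasing $a$, we get $U_{-\delta}<u_j$ over $B$. Thus $A_j$ misses $B\cap\{d>-\delta/2\}$, which contradicts $x_0\in K$.
\end{proof}

\section{The nonlinear problem}

\subsection{The proof of Theorems \ref{th1} and \ref{th2}}

By the remark after Definition~\ref{defm} and by Proposition~\ref{prgen}, it suffices to prove (i) and (ii) when $N$ is matched.

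The mean curvature of the normal graph of $v$ over $N_\lambda$ is $H+\cL_\lambda v+Q(v)$. The hypersurfaces $N_\lambda$ have bounded geometry at scale $r$. Hence, as long as $[v]_2$ and $[v']_2$ are small compared with $r$,
\[
[Q(v)-Q(v')]_0\leq c\,r^{-3}\,([v]_2+[v']_2)\,[v-v']_2 .
\]
Since $\mu+1=n/2$ and $r^{-n/2}\leq c\,\lambda^{-n/2}\beta$, it follows that
\[
\|Q(v)-Q(v')\|_*\leq c\,\lambda^{-n/2}\,(\|v\|+\|v'\|)\,\|v-v'\|
\]
whenever $\|v\|$ and $\|v'\|$ are small compared with $\lambda^{n/2}$. By Lemma~\ref{leerr} and Proposition~\ref{prlin}, for a large constant $c$ and small $\lambda$ the map $v\mapsto-\cL_\lambda^{-1}(H+Q(v))$ is a contraction of the ball $\|v\|\leq c\,\lambda^{(n+\eta)/2}$.

Let $N_j$ be the graph of its fixed point for $\lambda=e^{-2\pi j/\omega}$. It is a smooth minimal hypersurface. It is embedded and separating because $[v]_2/r\to0$ uniformly. By elliptic regularity it has properties (a), (b), (c), so it is nondegenerate by Proposition~\ref{prlin}. These properties also give the convergence of $N_j$ and of $|N_j|$. By \eqref{cone}, the cones are unstable on every annulus whose radii have a ratio greater than $e^{\pi/\omega}$. So $N^*$ has infinite index, and by (a) the index of $N_j$ tends to infinity. This proves (i).

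Theorem~\ref{thPR} applies to each $N_j$ and gives solutions $u_{j,\e}$ for $\e<\e_j$. If $j(\e)$ tends to infinity slowly enough as $\e\to0$, then $u_\e:=u_{j(\e),\e}$ satisfies \eqref{conv}. This proves (ii). \qed

\subsection{The proof of Theorem \ref{th3}}\label{ss3}

All the constructions are made on $S^8$, and then multiplied by a flat torus $T^{n-7}$. We write $C=C_{5,1}$, and $B_a$ for the ball of radius $a$ about $o=0\in\R^8\subset S^8$.

\medskip\noindent
{\bf Step 1. The metrics.} Let $M^+$ be the connected set $E^+\cap B_7$ with its edge rounded outside $B_6$. Let $N:=\del M^+$ and $M^-:=S^8-\overline{M^+}$. Start from a metric which is Euclidean in $B_6$. By \eqref{conf}, a conformal change supported outside $B_5$ gives a metric $g_0$ for which $N$ is minimal. We take $r=|x|$ in $B_4$ and $r\geq4$ elsewhere. Set
\[
\psi:=r^{-4/3},\qquad\psi_1:=r^{-5/2},
\]
and let $\cL^0$ and $H^0_2$ be the Jacobi operator and the function $H_2$ of $N$ for $g_0$. By \eqref{L7},
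\[
\cL^0\psi=\tfrac{10}9\,r^{-10/3},\qquad\cL^0\psi_1=-\tfrac14\,r^{-9/2}\qquad\text{in }B_4 .
\]
Let $c_2$ be strictly larger than the supremum of $r^3|H_2|$ on $C$, $T$ and $T'$. Choose $r_0\in(0,1/2)$ such that
\begin{equation}\label{r0}
c_1\,r^{-1/3}\geq m_2\,c_2+2\qquad\text{for }r\leq2r_0 .
\end{equation}
Let $\chi:N\to[0,1]$ be smooth, equal to $0$ for $r\leq r_0$ and to $1$ for $r\geq2r_0$. We define $g_\pm:=e^{2f_\pm}g_0$, where $f_\pm$ vanishes in $B_{r_0}$ and
\[
f_\pm=\chi\,\big(b_2\,d^2\pm b_3\,d^3\big)
\]
near $N^*$, in Fermi coordinates for $g_0$. The signed distances to $N$ for $g_\pm$ and $g_0$ differ by $O(d^3)$. So \eqref{conf} shows that $N$ is minimal for $g_\pm$, with
\[
\cL=\cL^0-14\,b_2\,\chi,\qquad H_2^\pm=H_2^0\mp21\,b_3\,\chi .
\]
We first choose $b_2$ so large that
\begin{equation}\label{stab}
\cL\psi_1\leq-c\,r^{-2}\psi_1\quad\text{on }N^*,\qquad c>0 .
\end{equation}
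Next, observe that
\[
\cL\psi\mp m_2H_2^\pm=\cL^0\psi\mp m_2H_2^0+\chi\,(21\,m_2\,b_3-14\,b_2\,\psi).
\]
Using \eqref{r0} for $r\leq2r_0$, and $\chi=1$ elsewhere, we can choose $b_3$ so large that
\begin{equation}\label{force}
\cL\psi\mp m_2H_2^\pm\geq2\,r^{-3}\quad\text{on }N^* .
\end{equation}

Assertion (i) is clear. The stability inequality in (ii) follows from \eqref{stab} by writing $w=\psi_1h$ and integrating by parts. If $w$ is a bounded Jacobi field, then $w/\psi_1$ tends to $0$ at the singular set, and \eqref{stab} and the maximum principle give $w=0$.

\medskip\noindent
{\bf Step 2. The barriers.} Put $\rho:=\e^{6/7}$, so that $\rho^{7/3}=\e^2$. Normal graphs are taken with respect to $g_0$.

For small $\lambda>0$, Lemma~\ref{leT} and a cutoff give a smooth closed hypersurface $T_\lambda\subset M^+$, depending smoothly on $\lambda$. It coincides with $\lambda T$ in $B_1$, and for $r\geq r_0/4$ it is the graph over $N$ of $\lambda^{7/2}\psi_1+O(\lambda^7)$. By Lemma~\ref{leT} and \eqref{stab}, there is $\lambda_0>0$ such that, for both metrics,
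\begin{equation}\label{Tl}
H\leq-c\,\lambda^{7/2}\,r^{-9/2}\quad\text{on }T_\lambda,\qquad0<\lambda\leq\lambda_0 .
\end{equation}

In the same way, let $T'_\e$ coincide with $\rho T'$ in $B_1$ and be the graph over $N$ of $\e^2\psi+O(\e^4)$ for $r\geq r_0/4$. We claim that
\begin{equation}\label{Tp}
H+m_2\,\e^2H_2\geq\e^2r^{-3}\quad\text{on }T'_\e,\text{ for the metric }g_- .
\end{equation}
In $B_{r_0}$ we have $H\geq c_1\e^2r^{-10/3}$, and \eqref{r0} applies. Outside $B_{r_0}$ the left side equals $\e^2(\cL\psi+m_2H_2^-)+O(\e^4)$, and \eqref{force} applies.

Finally, for $R\rho\leq\lambda\leq\lambda_0$, let $\Sigma_\lambda$ be the normal graph of $-\e^2r^{-4/3}$ over $T_\lambda$. The size of this displacement relative to $r$ is
\[
e:=(\rho/r)^{7/3}\leq c\,R^{-7/3}.
\]
We claim that, if $R$ is fixed large enough and $\lambda_0$ small enough, then for small $\e$ all the $\Sigma_\lambda$ satisfy \eqref{barrier} for the metric $g_+$.

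In $B_{r_0}$, the Jacobi operator of $\lambda T$ maps $r^{-4/3}$ to $\big(\frac{10}9+O((\lambda/r)^{7/2})\big)r^{-10/3}$. Therefore
\[
H\leq-\frac1r\Big((c_1-c\,e)\,(\lambda/r)^{7/2}-c\,e^2\Big)-\frac{10}9\,\e^2r^{-10/3}.
\]
Since $e^2\leq c\,R^{-14/3}(\lambda/r)^{7/2}$, the large parenthesis is positive for large $R$. For large $R$ we also have $|H_2|\leq c_2r^{-3}$, and \eqref{barrier} follows from \eqref{r0}. Outside $B_{r_0}$ we have
\[
H+m_2\,\e^2H_2=\lambda^{7/2}\cL\psi_1-\e^2\big(\cL\psi-m_2H_2^+\big)+O(\lambda^7+\e^4),
\]
and \eqref{barrier} follows from \eqref{stab} and \eqref{force}. This proves the claim.

The hypersurfaces $T'_\e$ and $\Sigma_\lambda$ have bounded geometry at scale $r$, and on them $r\geq c\rho\geq\e^{9/10}$.

\medskip\noindent
{\bf Step 3. Existence for $g_-$.} Fix $\lambda\leq\lambda_0$. By \eqref{Tl}, Lemma~\ref{lesub} applies to $T_\lambda$ for small $\e$ and gives a strict subsolution $\underline U$. By \eqref{Tp}, it also applies to $T'_\e$ with the reverse orientation. Changing the sign of the resulting function, we get a strict supersolution $\overline U$. Since $T_\lambda$ is a fixed compact subset of $M^+$ and $T'_\e\to N$, we have $\underline U<\overline U$ for small $\e$.

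A minimizer of $E_\e$ among the functions between $\underline U$ and $\overline U$ is a solution of \eqref{AC}. It lies strictly between them, hence it is stable. As $\e\to0$, it tends locally uniformly to $1$ on the positive side of $T_\lambda$ and to $-1$ in $M^-$. Letting $\lambda$ tend to $0$ slowly with $\e$, we obtain (iii).

\medskip\noindent
{\bf Step 4. Nonexistence for $g_+$.} Suppose that $u_j$ are solutions with $\e_j\to0$ whose nodal sets converge to $N\times T^{n-7}$. Since $M^+$ is connected and $W$ is even, we may assume that $u_j>0$ over each compact subset of $M^+$ for large $j$. Then $U_{\Sigma_{\lambda_0}}<u_j$ for large $j$. Decreasing $\lambda$ continuously, we obtain
\[
U_{\Sigma_{R\rho_j}}<u_j,\qquad\rho_j:=\e_j^{6/7}.
\]
Let $A_j$ be the projection of $\{u_j\leq0\}$ to $S^8$. It lies within distance $\e_j$ of the negative side of $\Sigma_{R\rho_j}$. Moreover $\delta_j:=\mathrm{dist}(o,A_j)\to0$, because $o\in N$.

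We claim that there is a closed set $K$ which satisfies the conclusion of Lemma~\ref{letouch} and
\begin{equation}\label{K}
\emptyset\neq K\subset\overline{E^-}-\{0\}.
\end{equation}
After passing to a subsequence, there are two cases.

If $\delta_j/\rho_j\to\infty$, let $K$ be a subsequential limit of $A_j/\delta_j$. Lemma~\ref{letouch} applies because $\e_j/\delta_j\to0$ and the metric is flat near $o$. The rescaled barriers converge to $C$, so $K\subset\overline{E^-}$. Finally $\mathrm{dist}(0,K)=1$.

If $\delta_j/\rho_j$ is bounded, let $K\neq\emptyset$ be a subsequential limit of $A_j/\rho_j$. Lemma~\ref{letouch} applies because $\e_j/\rho_j\to0$. The rescaled barrier is now the normal graph of $-r^{-4/3}$ over $RT$, whose height above $C$ is
\[
R^{7/2}r^{-5/2}-r^{-4/3}+o(r^{-4/3})<0\qquad\text{for large }r .
\]
Hence $K-B_{R'}\subset E^-$ for some $R'$. If $x_0$ is small, the compact set $K\cap\del B_{R'}$ does not meet $x_0+\overline{E^+}$. If $K\cap B_{R'}$ met $x_0+E^+$, there would be a largest $a>0$ for which the leaf $x_0+aT$ meets $K\cap\overline{B_{R'}}$. The contact would take place in $B_{R'}$, and since $H<0$ on this leaf, this contradicts Lemma~\ref{letouch}. So $K\cap B_{R'}$ does not meet $x_0+E^+$. Taking $x_0=0$ gives $K\subset\overline{E^-}$. Taking $x_0$ small with $-x_0\in E^+$ gives $0\notin K$. This proves \eqref{K}.

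Let $D$ be the hypersurface of Lemma~\ref{lecap}, oriented toward the origin, so that $H<0$. By \eqref{K} there is a smallest $a>0$ for which $aD$ meets $K$. Near a point of contact, $K$ lies on the side of $aD$ away from the origin. This contradicts Lemma~\ref{letouch}, and (iv) is proved. \qed

\end{document}
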